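# COEXISTENCE OF COMPETING CONTACT PROCESSES WITHOUT FOREST FIRES

Claude

*Autonomous unpublished manuscript*

Chan and Durrett [*Ann. Appl. Probab.* **16** (2006) 1155–1165] showed that two contact processes can coexist on $\mathbb Z^2$ if they disperse differently and blocks of sites are cleared by forest fires. We show that neither ingredient is needed. For any two unequal death rates, coexistence holds for an open set of birth rates, both in the nearest-neighbor model in high dimensions and for a suitable common neighborhood in every dimension. This disproves Neuhauser's conjecture that the species with the larger reproductive ratio always wins. We also show that the conjecture fails for the nearest-neighbor model in every dimension $d\ge2$.

**1. Introduction.** We study two species that compete for the sites of $\mathbb Z^d$. A site is vacant or holds one particle, of type 1 or 2. Both species use the same finite symmetric neighborhood $\mathcal N\subset\mathbb Z^d\setminus\{0\}$, and $x\sim y$ means $y-x\in\mathcal N$. The rules are:

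(i) A particle of type $i$ dies at rate $\delta_i$ and produces offspring at rate $\beta_i$.

(ii) The offspring goes to a uniformly chosen neighbor of its parent.

(iii) It is lost unless that site is vacant.

Let $\lambda_i=\beta_i/\delta_i$ be the reproductive ratios. The types *coexist* if there is a translation invariant stationary distribution under which both have positive density almost surely.

Neuhauser [12] proved that when $\delta_1=\delta_2$ the type with the larger ratio excludes the other, and conjectured that this holds for all death rates. The conjecture is Problem 1 in Durrett's survey [8]. Mountford, Barrios Pantoja and Valesin [11] proved complete convergence for equal death rates. Stover [14] gave conditions for survival with unequal death rates, all consistent with the conjecture. Nonrigorous work of de Oliveira and Dickman [5] found an advantage for the slower species when $\lambda_1=\lambda_2$.

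The coexistence results that we know of all change the model. Chan and Durrett [2] added forest fires and gave one species long-range dispersal. They expected a single winner without fires, even for different dispersal distributions. Later examples use seasons [3], a two-scale graph [10] or a tree [4]. We keep the rules (i)–(iii) as they are.

THEOREM 1. *Let $D\ge1$ and $\delta_1\ne\delta_2$. There is a neighborhood in $\mathbb Z^D$, containing the nearest neighbors and having all the symmetries of the lattice, for which the types coexist for an open set of $(\beta_1,\beta_2)$. This set contains points with $\lambda_1<\lambda_2$, with $\lambda_1=\lambda_2$ and with $\lambda_1>\lambda_2$.*

Thus the hypothesis $\delta_1=\delta_2$ in Neuhauser's theorem cannot be replaced by any other ratio of death rates. In high dimensions the nearest neighbors suffice, and we can locate the coexistence region. Let

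$$\sigma_\lambda(a,b)=\frac{\lambda(\lambda-1)(a^2-b^2)\,[(a-b)\lambda-2a]}{3(a+b\lambda)(a+2b\lambda)(2a+b\lambda)}.$$

THEOREM 2. *Fix $\delta_1,\delta_2$ and a compact set of pairs $(\lambda,\theta)$ satisfying*

$$\lambda>1,\qquad -\sigma_\lambda(\delta_1,\delta_2)<\theta<\sigma_\lambda(\delta_2,\delta_1).\tag{1}$$

*If $d$ is large, then for all these pairs the types coexist in the nearest-neighbor model on $\mathbb Z^d$ with $\lambda_2=\lambda$ and $\lambda_1=\lambda+\theta/(2d)^2$.*

If $\lambda>2\max(\delta_1,\delta_2)/|\delta_1-\delta_2|$, both values of $\sigma$ are positive, so the interval in (1) contains 0. For $\delta_1=2$, $\delta_2=1$, $\lambda=5$ it is $(-5/189,\,5/99)$.

The neighborhoods in Theorem 1 are sparse. They have the form

$$\mathcal N=\{\pm M^je_i:1\le i\le D,\ 0\le j<q\}\tag{2}$$

with $q$ and $M$ large. We do not know whether coexistence is possible for nearest neighbors on $\mathbb Z^2$. The conjecture, however, is false there too.

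THEOREM 3. *Let $d\ge2$ and let $\mathcal N$ contain the nearest neighbors. There is an $s<1$ such that the following holds for all large $\lambda$. If $\delta_1=\lambda$, $\delta_2=1$, $\lambda_1=\lambda$ and $\lambda_2=s\lambda$, then from any product measure with a positive density of 2's, the density of 2's stays bounded away from 0.*

To prove coexistence we show that each type can invade the other, in the spirit of [7]. Call one type the *invader* and the other the *resident*. Let their death rates be $a$ and $b$ and their ratios $\lambda'=\lambda+\theta\varepsilon^2$ and $\lambda$, where $N=2d$ and $\varepsilon=1/N$. The *family process* is the nearest-neighbor model on $\mathbb Z^d$ started with an invader at 0 and residents elsewhere, with one change that favors the residents. A vacant site with a fraction $f$ of resident neighbors becomes a resident at rate $b\lambda((1-h)f+h)$, where $h=N^{-3}$.

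Let $n_t$ be the number of invaders. Put $T=\alpha N^2\log N$ and $B=N^p$, and let $\tau$ be the time of the $B$th birth attempt by an invader.

PROPOSITION 1. *Let $(\lambda,\theta)$ range over a compact set on which $\lambda>1$ and $\theta+\sigma_\lambda(a,b)>0$. If $\alpha$, then $p$, and then $d$ are chosen large enough, $E(n_T;T<\tau)\ge N^3$.*

The growth rate of the family turns out to be $a\lambda^{-1}(\theta+\sigma_\lambda(a,b))\varepsilon^2$ to leading order. The term $\sigma$ comes from correlations among three sites, so the mean-field equations do not see it.

PROPOSITION 2. *In the setting of Proposition 1 there are a finite set $\Gamma$ and a time $T_*$, depending only on $\alpha,p,d$, with the following property. For the process (i)–(iii), started from a product measure with a positive density of invaders,*

$$\liminf_{j\to\infty}P(\Gamma\text{ contains an invader at time }2jT_*)\ge19/20.$$

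*The same holds on $\mathbb Z^D$ with the neighborhood (2), for a suitable finite $\Gamma$, if $d=Dq$ and $M$ is large.*

Sections 3 and 4 prove the two propositions and deduce Theorems 1 and 2. Section 5 proves Theorem 3.

**2. Preliminaries.** We build the process from Poisson marks. Each site carries invader death marks at rate $a$, resident death marks at rate $b$, *outgoing* invader arrows at rate $a\lambda'$ and *incoming* resident arrows at rate $b\lambda$. Each arrow has an independent uniform *step* in $\mathcal N$, which gives its other end. Each resident arrow is also labeled *wild* with probability $h$. The true process ignores these labels. In the family process a wild arrow fills a vacant target whatever the state of its source.

Every mark preserves the order resident $<$ vacant $<$ invader, as observed in [1] and [14]. So if the true process has an invader at $x$, its invaders from then on include those of a family process started at $x$.

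We use the standard comparison with oriented percolation, Theorems 4.2 and 4.3 of [6].

THEOREM 4. *For each $k$ there is a $\gamma_k>0$ with the following property. Call $(m,j)$, with $m+j$ even, good if the configuration at time $jT_*$, translated by $m$ times a fixed vector, lies in a given set. Suppose that whenever $(m,j)$ is good, there is an event of conditional probability at least $1-\gamma_k$ that makes both $(m\pm1,j+1)$ good. Suppose this event is determined by the current configuration and the marks during $[jT_*,(j+1)T_*]$ at a set of sites $\Gamma_m$, where $\Gamma_m\cap\Gamma_{m'}=\varnothing$ for $|m-m'|>k$. If the sites $(m,0)$ are good independently with a fixed positive probability, then $\liminf_jP((0,2j)\text{ is good})\ge19/20$.*

We also need two facts about joint cumulants $\mathbf K$. They are polynomial identities in the moments, so they hold for any linear functional $\mathbf E$ with $\mathbf E1=1$. The first is the product formula

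$$\mathbf K(fg,h_1,\dots,h_j)=\mathbf K(f,g,h_1,\dots,h_j)+\sum_{S\subset\{1,\dots,j\}}\mathbf K(f,h_S)\,\mathbf K(g,h_{S^c}).\tag{3}$$

The second is Cartier's formula (see [13], Section II.12). With $\omega=e^{2\pi i/k}$ and superscripts denoting independent copies,

$$\mathbf K(f_1,\dots,f_k)=\frac1k\,\mathbf E^{\otimes k}\prod_{i=1}^k\sum_{j=0}^{k-1}\omega^jf_i^{(j)}.\tag{4}$$

**3. Proof of Proposition 1.** Let $\xi_t$ be the family process and $\zeta_t$ the same process started from all residents. Three further sets of resident marks give independent copies $\zeta^1,\zeta^2,\zeta^3$ of $\zeta$. Distances are $\ell^1$ distances. The symbol $\Lambda$ stands for a power of $\log N$ that may change from line to line. Its exponent may depend on every constant except $d$.

3.1. *Exploring the family.* The *schedule* of a site lists the times of its marks in $[0,T]$, without steps or labels. A site is *regular* if each time interval of length $\log^2N$ contains a death mark of every kind and at most $C\log^2N$ arrows. For large $C$, the probability of being irregular is smaller than any power of $\varepsilon$.

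A *query* at $(y,t)$ decides whether $y$ is a resident just before time $t$, given the history of the invaders. It visits $y$ and reveals its schedule. If $y$ started as a resident and has had no resident death mark, the answer is yes. Otherwise the query goes backward through the resident arrows into $y$ since the last such mark, or since time 0 if there is none. It skips arrows that arrived while $y$ held an invader, and answers yes when it finds an *active* arrow, meaning one that is wild or whose source was a resident. If it finds none, the answer is no.

To test an arrow we reveal its label. If it is not wild we *follow* it, that is, we reveal its step and query its source. The verdict is recorded, so no arrow is tested twice. A wild arrow ends all pending queries. Hence the number of arrows followed by a query and its subqueries is dominated by a geometric variable with mean $N^3$.

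To explore the family, take the arrows leaving invaders in chronological order, follow each one, and query its target. This determines the invaders. Let $\mathcal G_t$ be the information revealed up to time $t\wedge\tau$.

The queries are the nodes of a tree, each located at the site it visits. The root is the original invader. The parent of a query is the query that launched it or, for the target of an invader arrow, the node at which the parent invader was born. Each edge has a fresh uniform step. Except with probability smaller than any power of $\varepsilon$, the tree has at most $J=N^{p+5}$ nodes and all visited sites are regular. Each node then has at most $C\log^2N$ children.

LEMMA 1. *Given $c$ and $r$, there is an $\ell$ such that the following holds with probability at least $1-N^{-c}$. Any two nodes located within distance $r$ of each other are joined by a path of at most $\ell$ edges. In particular, at most $\Lambda$ nodes lie within distance $r$ of any node. For two independent explorations from any two sites, nodes of different trees within distance $r$ have depths adding up to at most $\ell$.*

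PROOF. Stop the growth if the bound on size or degree is violated. Give each node $C\log^2N$ slots holding independent uniform steps, to be used in order by its children.

Suppose two nodes violate the claim. Consider the $\ell$ most recently created edges on the path joining them, or on their two paths to the roots. These edges form two descending chains, one possibly empty. Just before the first of them was created, the chains hung from two existing nodes through unused slots. There are at most $(2J)^3(\ell+1)(C\log^2N)^\ell$ choices for that moment, the two nodes and the slots. For each choice the $\ell$ steps are independent and uniform given the past. An $\ell$-step simple random walk ends in a given ball of radius $r$ with probability at most $C_{\ell,r}N^{r-\lfloor\ell/2\rfloor}$. Take $\ell$ large. □

After exploring up to time $t$, we will make boundedly many further queries at sites within a bounded distance of one or two invaders. Lemma 1 still holds if each of these is attached to its invader's node by a short dummy path. Indeed, generate the dummy paths by fresh uniform steps and condition them to end at the required sites. This costs a bounded power of $N$, which is absorbed by increasing $c$.

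3.2. *Bounds on cumulants.* Let $I_x,R_x,V_x$ be the indicators that $x$ is an invader, a resident, or vacant. A local function is *marked* if it vanishes when its support contains no invader. For marked $g$, let $\langle g\rangle$ be the sum of $g$ over all translates of $\xi_t$, averaged over the symmetries $\pi$ of $\mathbb Z^d$ that fix 0. This is a random variable, and $\langle I_0\rangle=n_t$.

Let $\rho$ be a formal variable with $\rho^2=0$, and put

$$\mathbf Eg=Eg(\zeta_t)+\rho\langle g-g^\circ\rangle,$$

where $g^\circ$ is $g$ with invaders replaced by vacancies. Write the cumulants of $\mathbf E$ as $\mathbf K=\kappa+\rho K$. Thus $\kappa$ is an ordinary cumulant of $\zeta_t$. We use $K$ only when some entry is marked. Then $\kappa=0$, and the $\rho$-terms of unmarked moments do not contribute to $K$.

Fix $c$ large compared with $p$. Let $e_t$ denote nonnegative variables with $Ee_t\le N^{-c}$. Write $\mathcal E_m$ for any variable $Y$ such that, uniformly in $t$,

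$$|E(Y\mid\mathcal G_t)|\le\Lambda\varepsilon^mn_t+e_t\qquad\text{on }\{t<\tau\}.$$

The *dimension* of a list of sites is the number of coordinates in which they do not all agree.

LEMMA 2. *Let $k\le4$ and $t\le T$. Let $x_1,\dots,x_k$ be sites within a bounded distance of each other, not necessarily distinct, of dimension $m$. Let $f_i$ be a bounded function of the state of $x_i$.*

(a) $|\kappa(f_1,\dots,f_k)|\le\Lambda\varepsilon^m$.

(b) *If $f_1=I_{x_1}$, then $K(f_1,\dots,f_k)=\mathcal E_m$.*

(c) *If $f_1=I_{x_1}$, then $\operatorname{Var}(\langle f_1\cdots f_k\rangle\mid\mathcal G_t)\le\Lambda n_t+e_t$ on $\{t<\tau\}$.*

PROOF. We begin with (b). By (4), $K$ is the average over the copies $\zeta^j$ of $\langle I_{x_1}\prod_{i\ge2}Y_i\rangle$, where

$$Y_i=f_i(\xi_t)+\sum_{j=1}^{k-1}\omega^jf_i(\zeta^j_t).$$

Fix an invader $x$ and a symmetry $\pi$. The corresponding term involves the sites $y_i=x+\pi(x_i-x_1)$. For $i=2,\dots,k$ in turn, query $y_i$ in each of the $k$ processes, and let $\Gamma_i$ be the set of sites visited. Let $\Gamma_1$ be the set visited in exploring the family. Join $i$ and $i'$ when $\Gamma_i\cap\Gamma_{i'}\ne\varnothing$, and let $S$ be the set of indices not connected to 1.

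Suppose $S\ne\varnothing$. The queries with $i\in S$ meet no invader and use only marks on $\bigcup_{i\in S}\Gamma_i$, a set that no other query visits. Permute the $k$ sets of resident marks cyclically on this set. This preserves the conditional measure and all the $\Gamma_i$, and multiplies $\prod Y_i$ by $\omega^{|S|}\ne1$. So the event $S\neq\varnothing$ contributes zero.

Suppose $S=\varnothing$. By Lemma 1, outside an event that contributes only to $e_t$, two intersecting sets $\Gamma_i,\Gamma_{i'}$ yield a chain of at most $\ell$ followed arrows from $y_i$ to $y_{i'}$, where $y_1=x$. Hence each of the $m$ coordinates in which the $y_i$ differ is the direction of an arrow followed from a node within a bounded distance of $x$. There are at most $\Lambda$ such arrows.

Those followed in exploring the family use a $\mathcal G_t$-measurable set of at most $\Lambda$ directions. The first $\Lambda$ new ones have independent uniform steps, so they cover $m'$ given directions with probability at most $(2\Lambda\varepsilon)^{m'}$. Finally, $\pi$ sends the $m$ coordinates to a uniformly random set of size $m$. Averaged over $\pi$, the conditional probability is therefore at most $\Lambda\varepsilon^m$. Summing over $x$ gives (b).

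The proof of (a) is the same, with $\Gamma_1$ the set visited by the queries at $x_1$ and no previously followed arrows.

For (c), consider the terms belonging to two invaders $x$ and $x'$. Their queries can be coupled with conditionally independent ones until the two groups visit a common site. By Lemma 1 the probability of this is negligible unless $x'$ is within a bounded distance of $x$. For each $x$ there are at most $\Lambda$ such $x'$. □

3.3. *The growth rate.* Put $v=1/\lambda$ and $u=1-v$. Let $u_t$ be the density of $\zeta_t$ and $v_t=1-u_t$. Then

$$u_t'=b\big(\lambda(u_tv_t-\kappa(V_0,V_{e_1}))-u_t\big)+O(h).\tag{5}$$

By Lemma 2(a), for some $c_0>0$,

$$u_t=u+O(e^{-c_0t}+\Lambda\varepsilon).\tag{6}$$

Let $\mathcal L$ be the generator of $\xi_t$, let $\mathcal A=\partial_t+\mathcal L$, and write $n=n_t$. Set

$$t_0=\log^2N,\qquad w_0=\frac{v(a+b\lambda)}{a(a+b)},\qquad \gamma=av\,(\theta+\sigma_\lambda(a,b)).$$

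LEMMA 3. *For $t_0\le t\le T$ there are a variable $X$ and a deterministic function $\eta$, with $\int|\eta|\,dt\le C$, such that*

$$X=w_0n+\mathcal E_1,\qquad \mathcal AX=\gamma\varepsilon^2w_0n+\eta(t)n+\mathcal E_3.$$

*Here $X$ is a linear combination, with time-dependent coefficients of bounded total size, of variables $\langle g\rangle$. Each $g$ is the product of $I_0$ and at most two indicators at sites within distance 2 of 0.*

PROOF. Write $Y\equiv_mY'$ if $Y-Y'=\mathcal AH+\mathcal E_m$, where $H$ is a linear combination, with bounded constant coefficients, of cumulants $K$ of positive dimension. An equation $\mathcal AK=-\mu K+Y+\mathcal E_m$ with a constant $\mu>0$ gives $K\equiv_mY/\mu$.

For the deterministic cumulants $\kappa$, read $\mathcal E_m$ as $O(\Lambda\varepsilon^m)$. The corresponding equation is then a stable ODE, whose transient is negligible after any fixed fraction of $t_0$. So all the estimates for $\kappa$ below hold for $t\ge t_0$.

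*Step 1: The equations.* Put $Z=aI+bR=b+(a-b)I-bV$, and define $I^*=-aI$ and $V^*=Z$. For $f\in\{I,V\}$,

$$\mathcal Lf_x=f_x^*-\lambda\varepsilon\sum_{w\sim x}V_xf_w^*,$$

apart from terms due to $\lambda'-\lambda$ and $h$. By (3) and Lemma 2, those terms contribute $\mathcal E_3$ to each equation below.

Take two or three distinct sites, of dimension $m\le2$, with a letter $I$ or $V$ at each. Only one site flips at a time. Hence $\mathcal A\mathbf K$ is the sum, over the entries $f_x$, of $\mathbf K$ with $f_x$ replaced by $\mathcal Lf_x$. We use the coefficient of $\rho$ if some letter is $I$, and the $\rho$-free part otherwise.

Expand $V_xf_w^*$ by (3). Suppose $w-x$ is in one of the $d-m$ directions in which the sites agree. Then every term except $\mathbf Ef^*\cdot\mathbf K(V_x,\dots)$ has total dimension at least $m+1$. By (6) and $1+\lambda u=\lambda$, these neighbors and the term $f_x^*$ together make the replacements

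$$I_x\mapsto-aI_x+a\lambda\rho n\,V_x,\qquad V_x\mapsto(a-b)I_x-b\lambda V_x,\tag{7}$$

up to $\mathcal E_{m+1}$. The other $2m$ neighbors have weight $\varepsilon$ each, and we call their contributions *sources*. To leading order, the values at a single site are

$$K(I,I)=n,\quad K(I,V)=-vn,\quad K(I,Z)=(a-bu)n,$$

$$\kappa(V,V)=uv,\quad\kappa(V,Z)=-buv,\quad \kappa(Z)=bu.$$

*Step 2: Pairs.* Use superscript 1 for the sites $(0,e_1)$ and superscript 2 for $(0,e_1+e_2)$. Let $\kappa^1,\kappa^2$ be the cumulants with letters $VV$. For the first pair, the entry $f$ receives the source $-\varepsilon\mathbf K(f^*,g)$, evaluated at the site of the other entry $g$. All other source terms are $\mathcal E_2$. Thus, up to $\mathcal E_2$,

$$\begin{aligned}
\mathcal A\kappa^1&=-2b\lambda\kappa^1+2\varepsilon buv,\\
\mathcal AK^1_{II}&=-2aK^1_{II}+2a\varepsilon n,\\
\mathcal AK^1_{IV}&=-(a+b\lambda)K^1_{IV}+(a-b)K^1_{II}+a\lambda\kappa^1n-\varepsilon(av+a-bu)n.
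\end{aligned}$$

Solving these in order,

$$\kappa^1=\varepsilon uv^2+O(\Lambda\varepsilon^2),\qquad K^1_{II}\equiv_2\varepsilon n,\qquad K^1_{IV}\equiv_2-\varepsilon v^2n.\tag{8}$$

Substituting in (5) gives

$$v_t=v+\varepsilon v^2+O(\Lambda\varepsilon^2).\tag{9}$$

For the second pair, each of the two common neighbors gives the entry $f$ the source $-\varepsilon\mathbf K^1(f^*,g)$. Up to $\mathcal E_3$,

$$\begin{aligned}
\mathcal A\kappa^2&=-2b\lambda\kappa^2+4\varepsilon b\kappa^1,\\
\mathcal AK^2_{II}&=-2aK^2_{II}+4a\varepsilon K^1_{II},\\
\mathcal AK^2_{IV}&=-(a+b\lambda)K^2_{IV}+(a-b)K^2_{II}+a\lambda\kappa^2n+2\varepsilon\big[(a+b)K^1_{IV}-(a-b)K^1_{II}\big].
\end{aligned}$$

Hence

$$\kappa^2=2\varepsilon^2uv^3+O(\Lambda\varepsilon^3),\qquad K^2_{II}\equiv_32\varepsilon^2n,\qquad K^2_{IV}\equiv_3-2\varepsilon^2v^3n.\tag{10}$$

*Step 3: Triples.* Use superscript 3 for $(x,y,z)=(0,e_1,e_1+e_2)$, with letters $f,g,k$. A source term whose factors have total dimension at least 2 is $\mathcal E_3$. In (3), the only terms of smaller dimension come from births between two of the three sites. Births from $y$ to $x$ contribute

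$$-\varepsilon\mathbf K(f_y^*,g_y,k_z)=-\varepsilon\big[\mathbf K^1(f^*g,k)-\mathbf Ef^*\,\mathbf K^1(g,k)-\mathbf Eg\,\mathbf K^1(f^*,k)\big].$$

Births from $x$ to $y$ contribute $-\lambda\varepsilon\,\mathbf K(f_x,g_x^*)\,\mathbf K^1(V,k)$. The births between $y$ and $z$ are obtained by exchanging $f$ and $k$. By (8), and in the sense of $\equiv_3$, these sources take the following values. The unit is $\varepsilon^2n$, except in the last row, where it is $\varepsilon^2$.

| $fgk$ | $y\to x$ | $x\to y$ | $y\to z$ | $z\to y$ | total |
|---|---|---|---|---|---|
| $III$ | $a$ | $0$ | $a$ | $0$ | $2a$ |
| $IIV$ | $-av^2$ | $auv$ | $bu-a$ | $0$ | $bu-a(1-v+2v^2)$ |
| $IVI$ | $-av$ | $0$ | $-av$ | $0$ | $-2av$ |
| $IVV$ | $av^2(v-u)$ | $-(a-bu)uv$ | $v(a-b+bv^2)-buv^2$ | $-buv^2$ | $2av^3-4buv^2$ |
| $VVV$ | $buv^2(u-v)$ | $bu^2v^2$ | $buv^2(u-v)$ | $bu^2v^2$ | $2buv^2(2-3v)$ |

By (7), $K^3_{fgk}\equiv_3t_{fgk}\,\varepsilon^2n$ and $\kappa^3=t_{VVV}\,\varepsilon^2+O(\Lambda\varepsilon^3)$, where

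$$\begin{aligned}
t_{III}&=\tfrac23,\qquad t_{VVV}=\tfrac23uv^3(2-3v),\\
(2a+b\lambda)\,t_{IIV}&=\tfrac23(a-b)+bu-a(1-v+2v^2),\\
(2a+b\lambda)\,t_{IVI}&=\tfrac23(a-b)-2av,\\
(a+2b\lambda)\,t_{IVV}&=(a-b)(t_{IIV}+t_{IVI})+a\lambda t_{VVV}+2av^3-4buv^2.
\end{aligned}$$

Let $\Delta=t_{IVV}+t_{VVV}/u$. The last equation gives

$$(a+2b\lambda)\Delta=(a-b)\big(t_{IIV}+t_{IVI}+\tfrac43v^2\big),$$

and the two before it give

$$(2a+b\lambda)\big(t_{IIV}+t_{IVI}+\tfrac43v^2\big)=\tfrac13u\,[a(1-2v)-b].$$

Comparing with the definition of $\sigma$,

$$\lambda\Delta=avw_0\,\sigma_\lambda(a,b).\tag{11}$$

For the straight patterns $(0,2e_1)$ and $(0,e_1,2e_1)$, every source term contains a cumulant of positive dimension and so is $\mathcal E_2$. The same triangular systems then give $K\equiv_20$ and $\kappa=O(\Lambda\varepsilon^2)$ for these patterns.

*Step 4: An identity for the drift.* Let $\bar f=\varepsilon\sum_{w\sim0}f_w$. Put $[Ig]=\langle I_0\bar g\rangle$ and $[IVg]=\langle\bar I\,V_0\,\bar g\rangle$. Directly from the rates,

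$$\begin{aligned}
\mathcal Ln&=a(\lambda'[IV]-n),\\
\mathcal L[II]&=2a(\lambda'[IVI]-[II]),\\
\mathcal L[IR]&=(a\lambda'+b\lambda)[IVR]-(a+b)[IR]+O(hn).
\end{aligned}$$

Define

$$W=\frac na-\frac{[II]}{2a}-\frac{[IR]}{a+b}.$$

Since $n=[II]+[IR]+[IV]$ and $[IV]=[IVI]+[IVR]+[IVV]$,

$$\mathcal LW=\lambda'[IVV]-[IV]+\frac{b(\lambda'-\lambda)}{a+b}[IVR]+O(hn).$$

By Lemma 2, $W=w_0n+\mathcal E_1$, $[IVV]=v^2n+\mathcal E_1$ and $[IVR]=uvn+\mathcal E_1$. Therefore

$$\mathcal LW=\lambda[IVV]-[IV]+avw_0\theta\varepsilon^2n+\mathcal E_3.\tag{12}$$

The same calculation for $\zeta_t$ shows that $\psi(t)=u_t/b-E(R_0R_{e_1})/(2b)$ satisfies

$$\psi'=\lambda E(\bar RV_0\bar V)-E(R_0\bar V)+O(h).\tag{13}$$

Both $u_t$ and $E(R_0R_{e_1})$ decrease in $t$, because $\zeta$ is attractive and starts from all residents. So $\eta=\psi'/u_t$ has $\int|\eta|\le C$.

Subtract $n/u_t$ times (13) from (12), and expand the moments in cumulants. For a path $x\sim y\sim z$ with $z\ne x$,

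$$\begin{aligned}
\langle I_xV_yV_z\rangle&=(v_t^2+\kappa^1)n+v_t(K^1_{IV}+K^2_{IV})+K^3_{IVV},\\
E(R_xV_yV_z)&=(v_t^2+\kappa^1)u_t-v_t(\kappa^1+\kappa^2)-\kappa^3,
\end{aligned}$$

with the straight patterns in place of 2 and 3 when the path is straight. Paths with $z=x$ contribute nothing. Hence, up to $\mathcal E_3$, the quantity $\lambda[IVV]-[IV]-\eta n$ equals

$$\big(\lambda(1-\varepsilon)v_t-1\big)\Big(K^1_{IV}+\frac{n\kappa^1}{u_t}\Big)+\lambda(1-\varepsilon)\operatorname*{avg}_{z\neq x}\Big\{v_t\Big(K^2_{IV}+\frac{n\kappa^2}{u_t}\Big)+K^3_{IVV}+\frac{n\kappa^3}{u_t}\Big\}.$$

By (9) the first coefficient is $-\varepsilon u+O(\Lambda\varepsilon^2)$, so by (8) the first term is $\equiv_30$. Straight paths have weight $1/(N-1)$ in the average, so their contribution is also $\equiv_30$. For bent paths, the pair term is $\equiv_30$ by (10), and the triple term is $\equiv_3\Delta\varepsilon^2n$. With (11) and (12),

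$$\mathcal LW\equiv_3\gamma\varepsilon^2w_0n+\eta n.$$

Take $X=W-H$, where $H$ is the combination of cumulants in this relation. By Lemma 2, $H=\mathcal E_1$. □

3.4. *Growth of the family.* It remains to integrate the drift and to control the stopping at $\tau$.

PROOF OF PROPOSITION 1. On $[0,t_0]$ use $n$ in place of $X$. There $\mathcal Ln=a(\lambda v_t-1)n+\mathcal E_1$, and $\int_0^{t_0}(|\lambda v_t-1|+\Lambda\varepsilon)\,dt\le C$ by (6). So on each of the intervals $[0,t_0]$ and $[t_0,T]$ we have a variable $X$ and a constant $w>0$ such that $|X|\le Cn$, $X=wn+\mathcal E_1$, and

$$|E(\mathcal AX\mid\mathcal G_t)-\gamma\varepsilon^2wn|\le(\bar\eta(t)+\Lambda\varepsilon^3)n+e_t\qquad\text{on }\{t<\tau\},\tag{14}$$

where $\int\bar\eta\le C$. The constants $C$ here and below do not depend on $p$. Let $m_j(t)=E(n_t^j;t<\tau)$.

We first bound $m_2$. A flip changes $X$ by at most $CN^2$, and only flips at $CN^2n$ sites can change it. Hence

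$$\mathcal A(X^2)\le2X\mathcal AX+CN^6n.$$

By Lemma 2(c), the conditional covariance of $X$ and $\mathcal AX$ is at most $\Lambda n+Ce_t$ in absolute value. By Jensen's inequality, $m_2(t)\le CE(X_t^2;t<\tau)+1$. Apply Dynkin's formula to $X^2_{t\wedge\tau}$ from the left endpoint $t_1$ of either interval, and use (14) together with $N^6n\le\varepsilon^2n^2+N^{14}$. This gives

$$m_2(t)\le Cm_2(t_1)+C+C\int_{t_1}^t\big((\varepsilon^2+\bar\eta)m_2+N^{14}\big)\,ds.$$

By Gronwall's inequality, $m_2(t)\le N^{C_1}$ for $t\le T$, where $C_1$ depends on $\alpha$ but not on $p$.

Birth attempts occur at rate $a\lambda'n$. Their number by time $T\wedge\tau$ therefore has second moment at most $CT^2N^{C_1}$, and

$$B\,P(\tau\le T)\le CT^2N^{C_1}/B\le\varepsilon\qquad\text{if }p\ge C_1+7.$$

Since $|X_\tau|\le CB$, the function $\phi(t)=E(X_{t\wedge\tau};t_1<\tau)$ equals $(w+O(\Lambda\varepsilon))m_1(t)+O(\varepsilon)$. As long as $\phi$ exceeds a fixed positive constant, (14) gives

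$$(\log\phi)'\ge(\gamma-o(1))\varepsilon^2-C\bar\eta.$$

This inequality itself keeps $\phi$ above such a constant, first on $[0,t_0]$ and then on $[t_0,T]$. It follows that $m_1(T)\ge N^{\gamma\alpha-o(1)}$. Choose $\alpha$ so that $\gamma\alpha\ge4$ on the compact set. □

**4. Proof of Proposition 2.**

4.1. *Runs.* A *run* from $x$ explores a family process started at $x$, using the marks in a time window of length $T$. It is aborted if $\tau\le T$, if it would exceed $J$ nodes, or if it meets an irregular site. Its *output* is the final set of invaders, or $\varnothing$ if it is aborted. If the true process has an invader at $x$ at the start of the window, it has invaders on the output at the end.

By Proposition 1 the output has mean size at least $N^3-1$. Its size is at most $B+1$, it lies within distance $J$ of $x$, and its law is invariant under the symmetries fixing $x$.

Let $|\cdot|$ be the Euclidean norm and $L=NJ^2$. Given a target $z$, call an output site $y$ *useful* if $|y-z|\le\max(|x-z|-\varepsilon,\,L)$.

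LEMMA 4. *The expected number of useful sites is at least $N^2/4$.*

PROOF. Let $w=z-x$. If $|w|<\sqrt d\,J^2$, every output site is useful. Otherwise, let $Y\ne0$ be an integer vector with $|Y|\le J$. A uniform symmetry $\pi$ satisfies $w\cdot\pi Y\ge\|w\|_\infty$ with probability at least $1/(4d)$. To see this, send a nonzero coordinate of $Y$ to the largest coordinate of $w$ with the right sign, and note that the rest of the inner product is symmetric. In that case

$$|w-\pi Y|^2\le|w|^2-2|w|/\sqrt d+J^2\le|w|^2-|w|/\sqrt d,$$

so $|w-\pi Y|\le|w|-\varepsilon$. The expected number is thus at least $(N^3-2)/(4d)$. □

4.2. *Block construction.* Put $G=3NL$, $T_*=GT$ and $Q=NGB^2$. Choose $c$ with $Q^2N^{-c}\le1/(NG)$. By Lemma 1 there is a constant $r$ such that independent runs from two sites more than $r$ apart visit a common site with probability at most $N^{-c}$. Call a set *separated* if its points are more than $r$ apart.

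LEMMA 5. *Start runs from a separated set of $Q$ sites, all using the same marks, and fix a target. With probability at least $1-C/(NG)$, their useful sites include a separated set of size $Q$.*

PROOF. The runs can be coupled with independent runs until two of them visit a common site, which has probability at most $Q^2N^{-c}$. For independent runs, Lemma 4 and Chebyshev's inequality give at least $QN^2/8$ useful sites, except with probability $CB^2/Q$.

Now apply Lemma 1 with distance $r$, at a further cost of $2Q^2N^{-c}$. Each output site is within distance $r$ of at most $\Lambda$ others from the same run. By regularity an output node has depth at least $T/\log^2N-1$, which exceeds $\ell$. So the outputs of different runs are more than $r$ apart. A greedy choice yields a separated set of size $QN^2/(8(\Lambda+1))\ge Q$. □

PROOF OF PROPOSITION 2. Let $z_m=2mLe_1$. Call $(m,j)$ good if at time $jT_*$ the Euclidean ball of radius $L$ about $z_m$ contains a separated set of $Q$ invaders. Under the initial product measure, the sites $(m,0)$ with $m$ even are good independently with positive probability.

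From a good site, apply Lemma 5 in $G$ successive windows with target $z_{m+1}$, and do the same with target $z_{m-1}$. The initial distance to either target is at most $3L=G\varepsilon$. So both $(m\pm1,j+1)$ are good with conditional probability $1-O(\varepsilon)$. All the visited sites lie within Euclidean distance $6L$ of $z_m$. For large $d$, Theorem 4 applies with $k=6$ and proves the claim on $\mathbb Z^d$.

Now let $d=Dq$. Map the basis vectors of $\mathbb Z^d$ to the vectors $M^je_i$ in (2), sending the first to $M^{q-1}e_1$. This homomorphism carries the nearest neighbors bijectively onto $\mathcal N$. If $M>12L$, it is injective on the tube $\mathbb Z\times[-6L,6L]^{d-1}$, as one sees by reading off digits in base $M$. The runs above use only marks at sites of this tube. Their images are therefore explorations of family processes on $\mathbb Z^D$, and the same construction applies there. □

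PROOF OF THEOREMS 1 AND 2. Suppose (1) holds. Proposition 2 applies with type 1 as the invader. It also applies with type 2 as the invader, since $-\theta+\sigma_{\lambda_1}(\delta_2,\delta_1)$ is bounded below by a positive constant for large $d$. Use the same $\alpha$ and $p$ for both.

Start from the product measure in which each type has density $1/2$. At the times $2jT_*$, both types are present in $\Gamma$ with probability at least $4/5$ for large $j$. Two given particles live for a further time $2T_*$ with a fixed positive probability. The process is Feller, so any limit $\nu$ of the Cesàro averages of its laws is stationary and translation invariant. By the above, $\nu$ gives positive probability to the set $\Omega_{12}$ of configurations containing both types.

The process cannot enter $\Omega_{12}$ from outside, so by stationarity it almost surely does not leave it. Hence $\nu(\cdot\mid\Omega_{12})$ is stationary and translation invariant. By the ergodic theorem, both types have positive density almost surely under this measure. This proves Theorem 2.

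For Theorem 1, apply the same argument on $\mathbb Z^D$. Let $(\lambda,\theta)$ range over a small rectangle about a point $(\lambda_0,0)$ with $\lambda_0>2\max(\delta_1,\delta_2)/|\delta_1-\delta_2|$. □

**5. Proof of Theorem 3.** Now $N=|\mathcal N|$ is fixed. We first identify the limit $\lambda\to\infty$. It is a process of sets $A\subset\mathbb Z^d$ without isolated points, where $A$ is the set of 1's and all other sites hold 2's. With $k_x$ the number of neighbors of $x$ in $A$, the moves are:

(a) A site $x\notin A$ with $k_x\ge1$ is added at rate 1.

(b) A site $x\in A$ is removed at rate $s(N-k_x)/k_x$, along with any points that this leaves isolated.

(c) A component of $A$ with two points is removed at rate $2N$.

LEMMA 6. *Freeze the sites outside a finite box in state 1, in both processes. Start from a configuration with no vacancies and no isolated 1's. As $\lambda\to\infty$, the law of the two-type process at any fixed time converges to that of the limit process.*

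PROOF. Call a configuration *settled* if it has no vacancies and no isolated 1's. A vacancy with $k$ neighboring 1's and $k'$ neighboring 2's is filled by a 1 at rate $\lambda^2k/N$ and by a 2 at rate $s\lambda k'/N$. We list the excursions from a settled state.

A 2 at $x$ dies at rate 1. If $k_x\ge1$, it is replaced by a 1 with probability $1-O(1/\lambda)$, which is move (a). If $k_x=0$, it is replaced by a 2 in time $O(1/\lambda)$.

A 1 at $x$ dies at rate $\lambda$. With probability $1-O(1/\lambda)$ the next event replaces it by a 1, in time $O(\lambda^{-2})$. Two alternatives have probability of order $1/\lambda$:

- A 2 is born at $x$ first, with probability $\sim s(N-k_x)/(\lambda k_x)$. Any 1's left isolated then die and are replaced by 2's in time $O(1/\lambda)$. This is move (b).
- A given 1 at another site $y$ dies first, with probability $\sim N/(\lambda k_x)$. Unless $\{x,y\}$ is a component, both sites are refilled by 1's with probability $1-O(1/\lambda)$. If it is a component, both are refilled by 2's in time $O(1/\lambda)$. The two orders of death give total rate $2N$, which is move (c).

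During an excursion of duration $O(1/\lambda)$, the expected number of other 1's that die is $O(1)$, and each is replaced by a 1 with probability $1-O(1/\lambda)$. So all remaining possibilities have total rate $O(1/\lambda)$. The same rates and durations show that the state at a fixed time is settled with probability $1-O(1/\lambda)$. □

When $s=1$, moves (a) and (b) leave the expected number of edges inside $A$ unchanged, so move (c) tips the balance toward the 2's. We exploit this with exponential weights, a device going back to Grannan and Swindle [9].

LEMMA 7. *There are $s<1$ and $C_0$ with the following property. If $A_0$ misses $[-L,L]^d$, then $A_{C_0L}$ misses $[-3L,3L]^d$ with probability tending to 1 as $L\to\infty$, uniformly in $A_0$.*

PROOF. Let $\varphi(x)=e^{-\alpha\|x\|_1}$, and give the edge $xy$ the weight $\varphi(x)+\varphi(y)$. Let $U$ be the total weight of the edges inside $A$, let $F$ be that of the edges leaving $A$, and let $U^*$ be that of the edges forming two-point components. Until $s$ and $\alpha$ are fixed, constants are uniform in $s\in[1/2,1]$ and $\alpha\le1$.

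Move (a) increases $U$ at rate $F$. Move (b) at $x$ deletes $k_x$ edges at rate $s(N-k_x)/k_x$, and $N-k_x$ edges leave $A$ at $x$. The weights of the edges at $x$ agree within a factor $e^{C\alpha}$. Hence, with $\mathcal L$ now the generator of the limit process,

$$\mathcal LU\le(1-se^{-C\alpha})F-2NU^*.\tag{15}$$

Every move occurs at a boundary edge and has bounded rate and range. So $\mathcal LF\le CF$, and $EF_t\le CF_0$ for $t\le1$.

Next take a boundary edge $xy$ with $y\notin A_0$, and a cube about $y$ of large fixed size. Since $d\ge2$, the cube with $y$ removed is connected, so moves (a) can fill it starting from $x$. Choose nearest neighbors $z,z'$ deep inside the cube and not adjacent to $y$. The cube without $z,z'$ is connected, so moves (b) can then empty it, spreading out from $y$. This leaves $\{z,z'\}$ as a component. With probability bounded below, exactly these moves occur by time $1/2$ and nothing else happens near the cube by time 1. Thus $EU_t^*\ge cF_0$ for $t\in[1/2,1]$.

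Fix $s<1$ close to 1 and $\alpha$ small. Integrating (15) gives $EU_1\le U_0-c'F_0$ with $c'>0$.

The probability measure $\mu$ proportional to $\varphi$ is a product of two-sided geometric laws, so it satisfies a Poincaré inequality. Applied to $1_A$, this gives $\mu(A)(1-\mu(A))\le C_\alpha F$. Also $\varphi(A)\le U\le N\varphi(A)$, since $A$ has no isolated points. So for some $\chi\in(0,1)$,

$$EU_1\le(1-\chi)U_0\qquad\text{whenever }U_0\le1/2.$$

Choose an integer $j$ with $e^\alpha(1-\chi)^j\le1$, and let $C_0=3dj$. Given $z\in[-3L,3L]^d$, move the center of $\varphi$ from 0 to $z$ by one nearest-neighbor step every $j$ time units, and then leave it at $z$. Each step multiplies $U$ by at most $e^\alpha$. At integer times, $(1-\chi)^{-(t\bmod j)}U_t$ is therefore a supermartingale until it exceeds $1/2$. Its initial value is at most $Ce^{-\alpha L/2}$, and if $z\in A_{C_0L}$ its final value is at least 1. Hence $P(z\in A_{C_0L})\le Ce^{-\alpha L/2}$. Sum over $z$. □

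PROOF OF THEOREM 3. Start the limit process from the complement of $[-L,L]^d$. Its rates are bounded and of finite range, so influence spreads at a bounded speed. Hence there is a $k$, independent of $L$, such that Lemma 7 remains true when the sites outside $[-kL,kL]^d$ are frozen in state 1. Choose $L$ so that the failure probability is below $\gamma_k/2$.

By Lemma 6, for large $\lambda$ the frozen two-type process fills $[-3L,3L]^d$ with 2's at time $T_*=C_0L$ with probability at least $1-\gamma_k$. If all arrows are attached to their targets, this event depends only on marks in $[-kL,kL]^d$. By monotonicity, it gives the same conclusion for the true process from any configuration in which $[-L,L]^d$ is full of 2's.

Call $(m,j)$ good if $2mLe_1+[-L,L]^d$ is full of 2's at time $jT_*$. Theorem 4 shows that the origin holds a 2 at time $2jT_*$ with probability at least $9/10$ for large $j$. That particle lives for a further time $2T_*$ with probability $e^{-2T_*}$, so the density of 2's stays bounded away from 0. □
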